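\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\NN}{\mathcal N}
\newcommand{\m}{\mathfrak m}
\newcommand{\Sg}{\mathfrak S}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Tp}{Tp}

\begin{document}

\title[Thom polynomials as complete obstructions]{Thom polynomials as complete obstructions for maps of affine varieties}
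\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper proves a converse to Thom's theorem on singularities of maps. A nonzero Thom polynomial forces the corresponding singularity to occur. We show that for polynomial maps $X\to\C^p$ of a smooth affine variety, in the dimension where the singularity is expected at finitely many points, there is no other obstruction: {\em if the Thom polynomial vanishes in the Chow group $\CH_0(X)$, then some finite map has neither the singularity nor any of its degenerations.} Moreover every finite set which represents the Thom polynomial is exactly the singularity locus of some finite map. The elimination theorem also holds for multisingularities, so it includes an algebraic Whitney trick for $r$-fold points, $r\ge3$.

The results apply to every contact singularity or multisingularity whose algebra is finite dimensional, of dimension at least three. The relative dimension $p-\dim X$ has to exceed by at least three the least value for which the singularity exists. We do not assume that the singularity is simple or quasihomogeneous, or that the dimensions are nice.

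\smallskip
Since Thom's paper \cite{Th} most of the work on these polynomials has gone into computing them. Feh\'er and Rim\'anyi \cite{FR} identified them as first obstructions for the existence of a section, and developed the method of restriction equations of \cite{Ri}. Later methods use Hilbert schemes \cite{BS,FR2}, and the theory was extended to multisingularities in \cite{Kaz,Oh}. These results give necessary conditions for avoiding a singularity.

In differential topology sufficient conditions come from the Whitney trick and from $h$-principles. Both modify a map locally, which cannot be done with polynomials. In affine algebraic geometry the model for a sufficient condition is Murthy's theorem \cite{Mu}: a rank $n$ bundle on a smooth affine $n$-fold has a nowhere vanishing section if $c_n=0$. That theorem concerns arbitrary sections of a vector bundle. In our problem the section has to be the jet or multijet of a map, and the set to be avoided is an orbit closure whose boundary is in general unknown. Our method needs no information on this boundary.

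In Section \ref{obstruction} we define the obstruction. In Section \ref{method} we state the main Theorems \ref{main} and \ref{prescribed} and introduce {\em Whitney curves}, which replace Whitney discs. Section \ref{classical} reviews related work and the results we quote. In Section \ref{curves} we construct Whitney curves, in Section \ref{moves} we bring a map to a standard position along such a curve, and in Section \ref{cancel} we cancel the singular points. Section \ref{examples} contains examples.

\section{Thom classes as obstructions}\label{obstruction}

We work over $\C$. Throughout, $X$ is a smooth irreducible affine variety of dimension $n$, and maps are morphisms. A map of affine varieties is finite if and only if it is proper.

A {\em generic} element of an infinite dimensional affine space of functions or sections means a point of a dense open subset of a sufficiently large finite dimensional affine subspace. We often use the usual count: if for each point of an $s$-dimensional variety the bad parameters have codimension greater than $s$, then a generic parameter is bad for no point.

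\subsection{Singularities and Hilbert schemes}
A multisingularity is given by a finite dimensional algebra $Q=Q_1\times\dots\times Q_r$ with $Q_i$ local. The case $r=1$ is that of a contact singularity. Suppose that a minimal presentation of $Q_i$ as a quotient of a power series ring has $s_i$ variables and $b_i$ relations. Put
$$m=\dim Q,\qquad \mu=m-1,\qquad a=\dim\Aut Q,\qquad \delta=\max_i\,(b_i-s_i)\ge0 .$$
Thus $\delta$ is the least relative dimension in which $Q$ occurs.

Let $H\subset\Hilb^m(X)$ be the set of subschemes isomorphic to $\Spec Q$, and let $\bar H$ be its closure. We write $I_\xi$ for the ideal and $|\xi|$ for the support of a subscheme $\xi$. In local coordinates $H$ is a product of translates of orbits of jet groups, so it is smooth and locally closed. It is the quotient by $\Aut Q$ of the smooth irreducible variety of embeddings $\Spec Q\to X$, and $\dim H=mn-a$. Its tangent vectors at $\xi$ are represented by derivations $\theta:\OO(X)\to\OO_\xi$, and $\theta$ represents zero if and only if $\theta(I_\xi)=0$.

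Let $\E$ be the rank $\mu$ bundle on $\bar H$ with fibers $\OO_\xi/\C$. A map $g:X\to\C^q$ defines a section of $\E^q$. Its zero scheme $Z(g)\subset\bar H$ consists of the subschemes on which $g$ is constant. At $\xi\in Z(g)\cap H$ the derivative of this section is $\theta\mapsto\theta g \bmod\C^q$.

\begin{definition}
The map $g$ is {\em $Q$-free} if $Z(g)=\emptyset$. A zero $\xi\in Z(g)$ is {\em transversal} if $\xi\in H$ and the derivative above is surjective. We say that $g$ {\em cuts out} $\xi$ if the components of $g-g(\xi)$ generate $I_\xi$ near $|\xi|$. A zero is {\em regular} if it is transversal and is an entire scheme theoretic fiber of $g$.
\end{definition}

For $q\ge n+\delta$, being $Q$-free means that $g$ has no multigerm with algebra $Q$, and no degeneration of such a multigerm. For $r=1$, the map $g$ cuts out a transversal zero at $x$ if and only if its germ at $x$ is stable with local algebra $Q$. This is Mather's infinitesimal criterion \cite{Ma}.

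\begin{observation}\label{embed}
If $g$ is finite, then the map $Z(g)\to\C^q$, $\xi\mapsto g(\xi)$, is proper. If $\xi$ is a regular zero, then over a neighborhood of $g(\xi)$ it is a closed embedding of a smooth variety.
\end{observation}

Indeed, $Z(g)$ is closed in the relative Hilbert scheme of $g$. The only point over $g(\xi)$ is $\xi$, and the differential $\theta\mapsto\theta g$ is injective because $g$ cuts out $\xi$.

From now on we assume that
\begin{equation}\label{range}
m\ge3,\qquad \ell\ge\delta+3,\qquad n=\mu\ell+a,\qquad p=n+\ell .
\end{equation}
The formula for $n$ says that $\dim H=\mu p$. In other words $n$ is the codimension of the multisingularity in the source, in relative dimension $\ell$. Since $n\ge3\mu$ and $\mu\ge\max(2,s_i)$, we have $n\ge6$ and $n\ge s_i+4$. For $\xi\in H$ the ideal $I_\xi$ is locally generated by at most $n+\delta\le p-3$ elements.

For a finite map $f$ let $D(f)\subset X$ be the closed set of points which lie in a fiber of length at least two.

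\begin{lemma}\label{generic}
There is a finite map $f:X\to\C^p$ such that $D(f)$ has codimension at least $3$ and $Z(f)$ consists of finitely many regular zeros. If $r=1$ we can also prescribe jets of $f$ at finitely many points, the assertion on $Z(f)$ then holding away from these points.
\end{lemma}

\begin{proof}
Embed $X$ in an affine space and let the components of $f$ be generic polynomials of large degree. Their leading forms have no common zero at infinity on $X$, so $f$ is finite. Such maps generate $\E^p$, whose rank is $\dim H$. Hence $Z(f)$ is finite, contained in $H$, and transversal.

For fixed $\xi\in H$, a generic $p$-tuple from $I_\xi$ defines $\xi$ as a scheme, since $p>n+\delta$. So the nonregular pairs $(\xi,f)$ lie in a proper subvariety of the irreducible variety of all pairs with $\xi\in Z(f)\cap H$. The latter has the same dimension as the space of maps, so all zeros of a generic $f$ are regular.

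Identifying two points, or killing a tangent direction, imposes $p$ conditions. Hence $\dim D(f)\le2n-p=n-\ell$. Prescribing finitely many jets does not affect these counts away from the given points.
\end{proof}

\subsection{The Thom class}
For a finite set $z\subset H$ let $\hat z$ be the zero-cycle on $X^r$ obtained by summing, for each $\xi\in z$, all orderings $(x_1,\dots,x_r)$ of $|\xi|$ with $\OO_{\xi,x_i}\cong Q_i$. For a finite map $\pi:X\to\C^n$ let $X^r_\pi\subset X^r$ be the $r$-fold fiber product of $X$ over $\C^n$. It is finite over each factor.

\begin{proposition}\label{class}
There is a class $\tau_Q(X)\in\CH_0(X)$ with the following property. Let $f:X\to\C^p$ be a finite map whose zero set $z=Z(f)$ is finite (possibly empty) and transversal. Let $\pi:X\to\C^n$ be a finite linear projection of $f$. Then $\hat z$ is rationally equivalent on $X^r_\pi$ to a cycle on the small diagonal $X\subset X^r$ whose class is $\tau_Q(X)$. In particular the first projection of $\hat z$ represents $\tau_Q(X)$.
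\end{proposition}

\begin{proof}
Consider the tuples $(x_1,\dots,x_r;\ \xi_1\subset\dots\subset\xi_r)$, where $\xi_r\in H$, the $x_i$ form an ordering as above, and $\xi_j$ is the part of $\xi_r$ supported at $x_1,\dots,x_j$. Let $\hat H$ be the closure of this set in the product of $X^r$ and the Hilbert schemes. It is proper over $X^r$, and over $H$ it is a finite \'etale cover.

On $\hat H$ the bundle $\E$ has a filtration with quotients $\OO_{\xi_1}/\C$ and
$$\mathcal K_j=\ker(\OO_{\xi_j}\to\OO_{\xi_{j-1}}),\qquad j=2,\dots,r.$$
Where $x_j\notin\{x_1,\dots,x_{j-1}\}$, the idempotent at $x_j$ is a nowhere vanishing section of $\mathcal K_j$. So the top Chern class of $\mathcal K_j$ takes a cycle on a closed subset to a class supported on the part of that subset where $x_j\in\{x_1,\dots,x_{j-1}\}$. It follows that $c_\mu(\E)\cap[\hat H]$ is represented by a cycle $\beta$ lying over the small diagonal. The part of $\hat H$ over the small diagonal is proper over $X$. We define $\tau_Q(X)$ as the pushforward of $c_\mu(\E)^{p-1}\cap\beta$ from this part to $X$.

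Let $\pi^!$ be the refined Gysin map to the zero scheme of the section $\pi$ of $\E^n$ on $\hat H$; see \cite[Ch.~6 and 14.1]{Fu}. This zero scheme is proper over $X^r_\pi$. The other $\ell$ coordinates of $f$ define the zeros of $f$ inside it, so their class is
$$c_\mu(\E)^\ell\cap\pi^![\hat H]=c_\mu(\E)^{\ell-1}\cap\pi^!\beta .$$
The right side lies over the small diagonal and pushes forward to $\tau_Q(X)$.
\end{proof}

\begin{remark}\label{tp}
For $r=1$ the class $\tau_Q(X)$ is the class of the singularity locus of a generic map. By Thom's theorem in its Chow ring form (see \cite{Oh}) it is the Thom polynomial $\Tp(Q)$ of relative dimension $\ell$, evaluated at $c_i=c_i(-TX)$. For $r>1$ it is the multisingularity class of \cite{Kaz,Oh}, with the points counted in all admissible orders. The proofs below use no formula for it.
\end{remark}

\section{Elimination of singularities---the method of Whitney curves}\label{method}

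\begin{theorem}\label{main}
Let $Q$, $\ell$, $n$ and $p$ satisfy (\ref{range}). A smooth irreducible affine variety $X$ of dimension $n$ admits a finite $Q$-free map to $\C^p$ if and only if $\tau_Q(X)=0$ in $\CH_0(X)$.
\end{theorem}

\begin{theorem}\label{prescribed}
Suppose in addition that $Q$ is local, and let $\Sigma\subset X$ be a finite set. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item $[\Sigma]=\Tp(Q)\bigl(c(-TX)\bigr)$ in $\CH_0(X)$.
\item There is a finite map $X\to\C^p$ which is stable with local algebra $Q$ at each point of $\Sigma$, and has no other germ in the closure of the contact class of $Q$.
\end{enumerate}
\end{theorem}

Both are consequences of the following cancellation theorem.

\begin{theorem}\label{cancellation}
Let $f:X\to\C^p$ be finite, with $Z(f)$ finite and $D(f)$ of codimension at least $3$. Let $z\subset Z(f)$ be a set of regular zeros such that $\hat z$ is rationally equivalent to zero on $X^r_\pi$, for some finite $\pi:X\to\C^n$. Then there is a finite map $\tilde f:X\to\C^p$ with $Z(\tilde f)=Z(f)\setminus z$ as sets. Up to an automorphism of $\C^p$, it agrees with $f$ modulo $\m_x^{2m}$ at every point $x$ in the support of a remaining zero.
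\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{prescribed}]
The conditions are necessary by Proposition \ref{class}. If $\tau_Q(X)=0$, take $f$ from Lemma \ref{generic}. By Proposition \ref{class} we can apply Theorem \ref{cancellation} to $z=Z(f)$.

For Theorem \ref{prescribed} take $f$ from Lemma \ref{generic}, with the jet of a stable germ with algebra $Q$ prescribed at each point of $\Sigma$. Such germs exist because $n$ is the codimension of the contact class. Let $z$ be the set of the other zeros. Then $[\Sigma]+[\hat z]=\tau_Q(X)$, so $[\hat z]=0$ and we can cancel $z$. Cutting out $\xi$ and transversality at $\xi$ depend only on the map modulo $I_\xi^2\supset\m_x^{2m}$. So they are preserved at the points of $\Sigma$.
\end{proof}

We fix $f$ and $z$ as in Theorem \ref{cancellation} until the end of Section \ref{cancel}. Put $N=2m$, and let $|z|$ be the union of the supports of the members of $z$. After a generic linear change of coordinates, any $p-2$ coordinates of $f$ cut out every member of $z$ and take different values on different members. Write $f=(f',f_p)$.

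The scheme $Z(f')$ is smooth of dimension $\mu$ at each $\xi\in z$. Choose in it a curvilinear subscheme of length $N$ at each $\xi\in z$, and let $\zeta\subset H$ be the union of these. If $\theta$ is a nonzero tangent vector of $\zeta$, then
\begin{equation}\label{velocity}
\theta f'\ \text{ is a nonzero constant vector.}
\end{equation}
Finally put $L=K_H\otimes(\det\E)^{\otimes p}$. At $\xi\in z$ the determinant of the derivative $T_\xi H\to\E_\xi^p$ of the section $f$ is a nonzero element $o_\xi\in L_\xi$. It plays the role of the sign of an intersection point.

\begin{definition}
A {\em Whitney curve} is a smooth affine curve $C\supset\zeta$, possibly disconnected, with a map $C\to H$, $c\mapsto\xi_c$, extending the inclusion of $\zeta$, such that:
\begin{enumerate}[(W1)]
\item the universal family $\Xi$ over $C$ maps to $X$ by a closed embedding;
\item $\Xi$ meets $D(f)$ only in $|z|$;
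\item there are a function $\psi\in\OO(C)$ with divisor $z$ and an isomorphism $K_C\cong L|_C$ which takes $d\psi$ to $o_\xi$ at every $\xi\in z$.
\end{enumerate}
\end{definition}

The proof of Theorem \ref{cancellation} has three steps. We first show that a Whitney curve exists. Next we change $f$, without changing its zeros, so that the schemes $\xi_c$ become fibers of $f'$. Then the last coordinate has the form $\psi v$ along $C$, with $v$ nowhere zero, and we replace it by $v$. Condition (W3) allows us to do this without creating zeros elsewhere.

\section{Classical results}\label{classical}

\subsection{Removal of singularities}
Whitney \cite{Wh} cancelled pairs of double points, and Mabillard and Wagner \cite{MW} cancelled $r$-fold points of piecewise linear maps in codimension at least three. Changing one coordinate at a time, under a constraint on the locus where the other coordinates degenerate, is the method of Gromov and Eliashberg \cite{GE}. We use it in Section \ref{moves}, together with generic shears of the kind used by Kaliman \cite{Kal}. The description of singularities by subvarieties of Hilbert schemes is also known; see \cite{BS,FR2,Oh}.

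\subsection{Zero-cycles on affine varieties}
Bloch, Murthy and Szpiro \cite{BMS} used the top Segre class in $\CH_0$ as an obstruction to embeddings of affine varieties. Embeddings and immersions correspond to the two algebras of dimension two, which are not treated here. Murthy's splitting theorem was extended to bundles of corank one in \cite{ABH}. The elements $o_\xi$ are local orientations in the sense of the theory of Euler class groups \cite{BhS}. We quote three facts.

\begin{fact}[{\cite[Cor.~3.4]{Mu}, \cite{Kr}}]\label{murthy}
Let $Y$ be a reduced irreducible affine variety of dimension $n\ge2$, and let $z$ be a finite set of smooth points. If a positive multiple of $[\OO_z]$ vanishes in $K_0(Y)$, then the ideal of $z$ is generated by $n$ elements.
\end{fact}

Murthy's theorem assumes that the subgroup of $K_0(Y)$ generated by the smooth points has no $(n-1)!$-torsion. This subgroup is torsion free by \cite{Kr}, which extends theorems of Roitman and Levine. The hypothesis of Fact \ref{murthy} holds if a multiple of $z$ is a sum of principal divisors on closed curves contained in the smooth locus. Indeed, coherent sheaves on such curves have finite projective dimension over $Y$.

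\begin{fact}[Serre, Murthy--Swan]\label{serre}
Let $S$ be a smooth affine surface, $z\subset S$ a finite set rationally equivalent to zero, and $\Lambda$ a line bundle. Given nonzero elements $o_\xi\in(K_S\otimes\Lambda)_\xi$ for $\xi\in z$, there is a section $(\psi,\sigma)$ of $\OO\oplus\Lambda$ with zero scheme $z$ and with $d\psi\wedge d\sigma=o_\xi$ at each $\xi\in z$.
\end{fact}

Indeed, Serre's construction, with extension class $(o_\xi^{-1})$, gives a rank two bundle with determinant $\Lambda$ and a section with these zeros and Jacobians. Its second Chern class is $[z]=0$. By \cite{MS} it has a nowhere vanishing section, so it is $\OO\oplus\Lambda$, compatibly with determinants.

\begin{fact}[Moving lemma]\label{moving}
Let $Y$ be a smooth quasiprojective variety of dimension at least $3$, and let $E\subset Y$ be a complete curve. A zero-cycle disjoint from $E$ and rationally equivalent to zero is a sum of principal divisors on closed curves disjoint from $E$.
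\end{fact}

For projective $Y$ this is the degree zero case of \cite[Part I, Ch.~II, Thm.~3.5.14]{Le}. In general apply it on a smooth projective completion, after subtracting a cycle at infinity.

\section{Construction of Whitney curves}\label{curves}

Let $\Sg$ be the group of permutations of $\{1,\dots,r\}$ which preserve the isomorphism types of the $Q_i$. Put $W=X^r/\Sg$, and let $\Delta\subset W$ be the image of the tuples with a repeated point. Taking supports gives a map $H\to W\setminus\Delta$, which embeds $\zeta$ by (\ref{velocity}). We call a closed subset of $W$ {\em proper over $X$} if its preimage in $X^r$ is finite over each factor.

\begin{lemma}\label{nfold}
There are an irreducible affine $n$-fold $Y$ with finitely many singular points and a finite map $Y\to W$ such that:
\begin{enumerate}[\rm(i)]
\item the image of $Y$ is proper over $X$, and the preimage of $\Delta$ has dimension at most $1$;
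\item $\zeta$ lifts to the smooth locus of $Y$, and the ideal of the support of this lift is generated by $n$ elements.
\end{enumerate}
\end{lemma}

We keep the names $\zeta$ and $z$ for the lift and its support.

\begin{proof}
For $r=1$ take $Y=X$ and apply Fact \ref{murthy}. Let $r\ge2$.

{\em A compactification.} Let $\overline{X^r}$ be the normalization of $\PP^{nr}$ in $X^r$, with respect to $\pi\times\dots\times\pi$. Write points of $\PP^{nr}$ as $[y_0:y_1:\dots:y_r]$, with $y_i\in\C^n$ for $i\ge1$. Let $B_\infty\subset\overline{X^r}$ be the preimage of $\bigcup_{i\ge1}\{y_0=0,\ y_i=0\}$. It has codimension $n+1$. A closed subset of $X^r$ whose closure misses $B_\infty$ is finite over each factor. The closure of $X^r_\pi$ misses $B_\infty$.

Choose a projective space $\PP$ of dimension greater than $n$ on which $\Sg$ acts, freely outside a closed subset $\PP_{\rm bad}$ of codimension greater than $n$. Put $V=(\overline{X^r}\times\PP)/\Sg$. Let $V_{\rm bad}$ be the image of $(B_\infty\times\PP)\cup(\overline{X^r}\times\PP_{\rm bad})$. It has codimension greater than $n$. The part $V^\circ$ of $V\setminus V_{\rm bad}$ lying over $W$ is smooth.

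{\em A nodal curve.} We construct a closed curve $A\subset V^\circ$, whose closure misses $V_{\rm bad}$, on which a multiple of $z$ is rationally equivalent to zero.

Lift $\zeta$ to $V^\circ$. Let $A_0$ be the part over $W$ of a generic complete intersection curve of large degree in $V$ containing $\zeta$. It is smooth, irreducible and affine, and its closure misses $V_{\rm bad}$. Choose on $A_0$ a divisor $z_1$ linearly equivalent to $z$ and disjoint from $z$.

In $W$ the image of $\hat z$ is $|\Sg|z$. We use the given rational equivalence of $\hat z$, and the preimage of $A_0$ in $X^r\times\PP$. Together they express the image of $|\Sg|z_1$ in $W$ as a sum of pushforwards of divisors $\operatorname{div}\varphi_j$ on smooth affine curves $A_j$, $j\ge1$. Each $A_j$ has a finite map to $X^r$, and the closure of its image misses $B_\infty$. Lift $A_j$ to $X^r\times\PP$ by a generic embedding of large degree of its completion in $\PP$. In this way the $A_j$ become smooth closed curves in $V^\circ$, disjoint from each other and from $A_0$, with closures missing $V_{\rm bad}$.

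The cycle $|\Sg|z_1-\sum_j\operatorname{div}\varphi_j$ on $V^\circ$ is disjoint from $z$ and has degree zero on every fiber over $W$. Each such fiber is covered by a copy of $\PP\setminus\PP_{\rm bad}$. In each fiber which meets the cycle, join the points of the cycle by the image of a generic rational curve of large degree in $\PP$. This image is a smooth complete rational curve in $V^\circ$, and it meets the previous curves only at these points. Let $E$ be the union of these rational curves, and put $A=E\cup\bigcup_{j\ge0}A_j$. Then $A$ has only nodes, $E$ is disjoint from $z$, and $|\Sg|z$ is rationally equivalent to zero on $A$.

{\em The $n$-fold.} Take a generic $n$-dimensional complete intersection of large degree in $V$ containing the closure of $A$. It is irreducible and misses $V_{\rm bad}$. Let $Y'$ be its part over $W$. Then $Y'\to W$ is proper, and its image is proper over $X$. By Bertini's theorem $Y'$ is smooth outside $A$. It is also smooth along $A$: at a point of $A$, dependence of the differentials of the equations has codimension at least $n-1$, because $A$ has embedding dimension at most $2$. Since $\Delta$ has codimension $n$, its preimage in $Y'\setminus A$ is finite.

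Pairs of distinct points of $V^\circ\setminus A$ in the same fiber over $W$ form a family of dimension $nr+2\dim\PP$. Lying on $Y'$ imposes $2(nr+\dim\PP-n)$ conditions on a pair. Since $r\ge2$, only finitely many pairs lie on $Y'$. So $E$ is the union of all curves contracted by $Y'\to W$.

Let $Y'\to Y\to W$ be the Stein factorization. Then $Y$ is affine, and $Y'\setminus E$ is the complement of a finite set in $Y$. By Fact \ref{moving}, the cycle $|\Sg|z$ is a sum of principal divisors on closed curves in the smooth locus of $Y$. Fact \ref{murthy} now gives (ii).
\end{proof}

\begin{lemma}\label{surface}
There are a smooth affine surface $S\supset\zeta$, in which $z$ is a complete intersection, and a map $S\to H$ extending the inclusion of $\zeta$, with the following property. The universal family over $S$ maps finitely and injectively to $X$, and over $S\setminus z$ this map is unramified and misses $D(f)$.
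\end{lemma}

\begin{proof}
Let $h_1,\dots,h_n$ generate the ideal of $z$ in $Y$. After elementary transformations we may assume that $h_2,\dots,h_n$ vanish on the curvilinear scheme $\zeta$. Define $S\subset Y$ by
$$h_i+\kappa_{i1}h_1+\kappa_{i2}h_2=0,\qquad i=3,\dots,n,$$
where the $\kappa_{ij}$ are generic functions vanishing to order $N$ on $z$. Then $S$ contains $\zeta$ and is smooth at $z$, and $z$ is defined in $S$ by $h_1,h_2$. The rest of $S$ lies in the open set where $(h_1,h_2)\ne0$. On this open set the equations take arbitrary values on any subscheme of length at most two.

Consequently $S\setminus z$ is a smooth surface which misses any given subset of codimension at least $3$. So it misses the singular points of $Y$, the preimage of $\Delta$, and the points whose configuration meets $D(f)$. For the last set we use that the $r$-sheeted cover of $Y$ outside $\Delta$, obtained by choosing a point of the configuration, is quasifinite over $X$.

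By the same quasifiniteness, the pairs of points of $Y$ whose configurations intersect form a set of dimension at most $n$. The locus where the differential of the map from the cover to $X$ has a $j$-dimensional kernel has dimension at most $n-j$. So the tangent directions killed by it form a set of dimension at most $n-1$. A pair of points or a tangent direction lies on $S$ under $2(n-2)>n$ conditions. Hence the $r$-sheeted cover $\tilde S$ of $S$ maps to $X$ injectively, and the map is unramified over $S\setminus z$. For pairs involving a point of $z$ we used that $|z|\subset D(f)$. The map $\tilde S\to X$ is finite by Lemma \ref{nfold}(i).

It remains to thicken the points. For each isomorphism type $Q_i$ let $S_i\subset\tilde S$ be the part which parametrizes points of this type, and let $\zeta_i\subset S_i$ be the preimage of $\zeta$. The family over $\zeta$ is given by maps $\zeta_i\times\Spec Q_i\to X$. The linear part of such a map consists of $s_i$ sections of the pullback of $TX$ over $\zeta_i$. Extend them generically over $S_i$. Outside $z$ the extensions are linearly independent modulo the tangent plane of $S_i$, because dependence has codimension $n-s_i-1\ge3$.

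Since $X$ is smooth and $S_i$ is affine, these data extend over the remaining nilpotent thickening to a map $S_i\times\Spec Q_i\to X$. The resulting maps define $S\to H$ and have the stated properties.
\end{proof}

\begin{proposition}\label{exists}
There is a Whitney curve.
\end{proposition}

\begin{proof}
Apply Fact \ref{serre} to $S$, with $\Lambda=L|_S\otimes K_S^{-1}$ and the elements $o_\xi$. Adding a multiple of $\sigma$ to $\psi$, or of $\psi$ to $\sigma$, changes neither the zero scheme nor $d\psi\wedge d\sigma$ at $z$. By the first operation we make $\psi$ a parameter on $\zeta$, and by the second we make $\sigma$ vanish on $\zeta$. Then replace $\sigma$ by $\sigma+\psi\kappa$, where $\kappa$ is a generic section of $\Lambda$ vanishing on $\zeta$. The curve $C=\{\sigma=0\}$ is smooth at $z$. It is smooth elsewhere by Bertini's theorem, since $\psi\ne0$ on $C\setminus z$.

The adjunction isomorphism $\omega\mapsto\omega\wedge d\sigma$ gives (W3). Lemma \ref{surface} gives (W2), and it gives (W1) once we know that $\Xi\to X$ is unramified at each point $x\in|\xi|$, $\xi\in z$. The tangent space of $\Xi$ there is spanned by $T_x\xi$ and the velocity of $x$ along $C$. The differential $df'$ kills $T_x\xi$, and by (\ref{velocity}) it does not kill the velocity. So the tangent map is injective.
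\end{proof}

\section{Moving the map along a Whitney curve}\label{moves}

Fix a Whitney curve $C$. Let $\Gamma\subset X$ be the reduced scheme of $\Xi$. It is a smooth closed curve, finite and \'etale over $C$. Let $J$, $J_\Xi$ and $\m$ be the ideals of $\Gamma$, $\Xi$ and $|z|$ in $\OO(X)$. Then $J\subset\m$ and $J^N\subset J_\Xi^2$.

\subsection{Elementary moves}
We first show that a projection which is finite on a curve can be put in general position without changing it along that curve.

\begin{lemma}\label{shear}
Let $M\subset\C^p$ be a closed subvariety of dimension $n$, and let $\Gamma'\subset M$ be a closed curve. Let $\rho:\C^p\to\C^{p-1}$ be a linear surjection which is finite on $\Gamma'$. There is an automorphism $\alpha$ of $\C^p$, congruent to the identity modulo $I_{\Gamma'}^N$, such that $\rho\alpha$ is finite on $M$ and $M\cap(\rho\alpha)^{-1}(\rho\Gamma')=\Gamma'$ as sets.
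\end{lemma}

\begin{proof}
Choose coordinates $(u,y,t)\in\C^{p-4}\times\C^3\times\C$ such that $\rho$ forgets $t$ and $y$ is a generic linear map on $\C^{p-1}$. Then $y$ is finite and injective on $\rho\Gamma'$. The set $M_1$ of points of $M$ with $y\in y(\Gamma')$ has dimension at most $n-2$. Indeed, the points over $\rho\Gamma'$ form a set of dimension at most $2$, and each other pair in $M\times\Gamma'$ imposes three conditions on $y$. By genericity of $y$ there is also a polynomial $R$ vanishing on $M$ whose top degree form is not identically zero on $\C^{p-4}\times0\times0$.

Let $\Gamma''\subset\C^4$ be the image of $\Gamma'$ under $(y,t)$, and let $P_1,\dots,P_k$ generate $I_{\Gamma''}^N$. Since $y$ is finite on $\Gamma''$, this ideal contains a polynomial $P_0$ which is monic in $t$. We can take its $t$-degree to be at least $2$ and greater than the $t$-degrees of $P_1,\dots,P_k$. For generic vectors $u_i\in\C^{p-4}$ put
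$$P=\sum_{i=0}^ku_iP_i,\qquad\alpha(u,y,t)=\bigl(u+P(y,t),\,y,\,t\bigr).$$
The polynomial $R(u-P,y,t)$ vanishes on $\alpha(M)$, and its leading coefficient in $t$ is a nonzero constant. So $\rho\alpha$ is finite on $M$.

A point of $M$ sent to $\rho\Gamma'$ lies in $M_1$. If its coordinates $(y,t)$ lie on $\Gamma''$, then it is fixed by $\alpha$, and it lies on $\Gamma'$ because $y$ is injective on $\rho\Gamma'$. At any other point of $M_1$ the value of $P$ is arbitrary. Being sent to $\rho\Gamma'$ then imposes $p-4>n-2$ conditions, so it does not occur.
\end{proof}

\begin{definition}
A map $g:X\to\C^p$ with $g\equiv f\bmod\m^N$ is a {\em modification} of $f$ if it is finite, $g^{-1}(g(\Gamma))=\Gamma$ and $Z(g)=Z(f)$ as sets, and it agrees with $f$ at the zeros outside $z$ in the sense of Theorem \ref{cancellation}.
\end{definition}

By (W2) and the regularity of the members of $z$, the map $f$ is a modification of itself.

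Let $e_1,\dots,e_p$ be the standard basis of $\C^p$. For $w\in\C^p\setminus\C e_p$ let $g^w$ be the composite of $g$ with $\C^p\to\C^p/\C w$.

\begin{definition}
Let $g\equiv f\bmod\m^N$. The vector $w$ is {\em admissible} for $g$ if:
\begin{enumerate}[({A}1)]
\item the composite $f''$ of $f$ with $\C^p\to\C^p/\langle w,e_p\rangle$ cuts out every member of $z$;
\item $g^w$ is finite on $\Gamma$;
\item in every fiber of $g^w$, the union of the localizations at the points of $\Gamma$ either has length less than $m$ or is a member of $z$.
\end{enumerate}
\end{definition}

These conditions depend only on $g$ modulo $J^N$.

\begin{lemma}\label{move}
Let $g$ be a modification of $f$, let $w$ be admissible for $g$, and let $\chi\in\m^N$. Then some modification of $f$ is congruent to $g+\chi w$ modulo $J^N$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{shear} to $g(\Gamma)\subset g(X)$ and replace $g$ by $\alpha g$. We may then assume that $g^w$ is finite and that $\Gamma$ is the full preimage of $g^w(\Gamma)$. Let $B$ be the image of $Z(g^w)$, which is closed, and let $\mathcal I\subset\OO(X)$ be generated by the pullback of the ideal of $B$. By (A3), the fibers over $B\cap g^w(\Gamma)$ are exactly the members of $z$. They are regular zeros of $g^w$.

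We claim that $\mathcal I+J=\m$. The zero sets agree. So we have to show that at $x\in|\xi|$, $\xi\in z$, the differential of $g^w$ does not map the tangent line of $\Gamma$ into the tangent space of $B$. This line is spanned by the value at $x$ of a derivation $\theta$ tangent to $C$. In the following computation we may replace $g$ by $f$, since they agree modulo $I_\xi^2$.

Suppose the contrary. By Observation \ref{embed} there is a derivation $\theta'$ such that $\theta'f^w$ is constant and equal to $(\theta f^w)(x)$. Then $\theta'f''$ is constant, and so is $\theta f''$ by (\ref{velocity}). They have the same value at $x$, so $(\theta-\theta')f''=0$. By (A1) the derivation $\theta-\theta'$ kills $I_\xi$, and hence $\theta f=\theta'f$. The class of this element in $\E_\xi^p$ lies in $\E_\xi e_p\cap\E_\xi w=0$. By transversality $\theta$ represents zero in $T_\xi H$, contradicting (\ref{velocity}). This proves the claim.

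It follows that $\m^N\subset\mathcal I+J^N$. Choose $h\in\mathcal I$ with $h\equiv\chi\bmod J^N$. By (W2) the supports of the zeros outside $z$ are disjoint from $\Gamma$. After multiplying $h$ by a suitable function congruent to $1$ modulo $J^N$, we may assume that it vanishes to order $N$ on these supports.

The map $g+hw$ has the same projection $g^w$. It has the same zeros as $g$, because $h$ vanishes on every member of $Z(g^w)$. So it is the required modification.
\end{proof}

\subsection{The standard position}
Let $\A\subset\OO(X)$ be the subring of functions whose restriction to $\Xi$ is pulled back from $C$. These functions are constant on each $\xi_c$. The section $f'$ of $\E^{p-1}|_C$ vanishes on $\zeta=\{\psi^N=0\}$. Therefore the components of $f'|_\Xi$ lie in $\OO(C)+\psi^N\OO(\Xi)$. Since $\psi$ lifts to an element of $\A\cap\m$, there is a map in $\A^{p-1}$ congruent to $f'$ modulo $\m^N$.

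Let $F=(F_1,\dots,F_{p-1})\in\A^{p-1}$ be generic with $F\equiv f'\bmod\m^N$. Let $G\in\OO(X)^p$ be generic with $G\equiv f\bmod\m^N$.

\begin{lemma}\label{model}\
\begin{enumerate}[\rm(i)]
\item Every $\xi_c$ is a transversal zero of $F$ and is cut out by $F$. The map $F$ is finite on $\Gamma$ and takes different values on different $\xi_c$.
\item For $1\le j\le p-1$ the vector $e_j$ is admissible for the map
$$(F_1,\dots,F_{j-1},G_j,\dots,G_p).$$
\end{enumerate}
\end{lemma}

\begin{proof}
The assertions at the members of $z$, including (A1), hold by the choice of coordinates in Section \ref{method}. The generic functions $F_i$ and $G_i$ have poles at all punctures of $\Gamma$, so they are finite on $\Gamma$.

The ideal $\A\cap\m^N$ of $\A$ contains a lift of $\psi^N$. Hence for $c\notin z$ it has the same jets along $\xi_c$ as $\A$, and it separates $\xi_c$ from every other $\xi_{c'}$. Consider the $(p-1)$-tuple $F$, or one of the $(p-1)$-tuples obtained in (ii) by deleting $G_j$. Taking the same value at a point of $\xi_c$ and a point of $\xi_{c'}$ imposes $p-1>2$ conditions on it, so this does not occur.

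It remains to show that, for fixed $\xi=\xi_c$ with $c\notin z$, each of the other assertions fails in codimension at least $2$. Let $t\in\A$ lift a local parameter of $C$ at $c$. Near $|\xi|$ we have $I_\xi=J_\Xi+(t)$.

{\em Cutting out.} For $x\in|\xi|$ the space $\A\cap I_\xi$ maps onto $I_\xi/\m_xI_\xi$, which has dimension at most $p-3$. So already for $p-2$ functions from $\A$, failing to cut out $\xi$ has codimension at least $2$.

{\em Transversality.} We may assume that $F$ cuts out $\xi$. The class $g$ of $F-F(\xi)$ modulo $I_\xi^2$ has the form $tu+h$. Here $u\in\C^{p-1}$, and the components of $h$ range over the $\OO_\xi$-submodule of $I_\xi/I_\xi^2$ given by $J_\Xi$. Differentiation along $C$ gives a derivation $\theta_0$ which kills $J_\Xi$ and has $\theta_0t=1$. Thus $u=\theta_0g$, and $u\ne0$ since $g$ generates $I_\xi/I_\xi^2$.

Fix $u$. The group of matrices $\Phi\in GL_{p-1}(\OO_\xi)$ with $\Phi u=u$ acts on the set of such $g$, and it is enough to count on each orbit. Put
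$$\mathcal M=\OO_\xi^{p-1}/\{\theta g:\theta\in T_\xi H\}.$$
The map $\theta\mapsto\theta g$ is injective, so $\dim\mathcal M=m(p-1)-\mu p=p-m$. The element $\Phi g$ is transversal if and only if $\Phi^{-1}(\C^{p-1})$ spans $\mathcal M$ over $\C$. The vector $u$ maps to zero in $\mathcal M$. Complete it to a basis of $\C^{p-1}$. The images of the other $p-2$ basis vectors under $\Phi^{-1}$ range over a dense open subset of $(\OO_\xi^{p-1})^{p-2}$. They fail to span $\mathcal M$ in codimension
$$(p-2)-(p-m)+1=\mu\ge2 .$$

{\em Condition (A3).} Consider the vector space of $N$-jets along $|\xi|$ of $(p-1)$-tuples of functions. The tuples having a fiber whose localizations at points of $|\xi|$ have total length at least $m$ form a closed cone $\mathcal B$. In the subspace of jets of $\A^{p-2}\times\OO(X)$, this cone has codimension at least $2$. Indeed, if the first $p-2$ functions cut out $\xi$, then the tuple lies in $\mathcal B$ only when the last function is constant on $\xi$, which imposes $\mu$ conditions.

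Every component of a cone contains the origin, so its codimension cannot increase on passing to a linear subspace. Hence $\mathcal B$ also has codimension at least $2$ in the larger space of jets of $\A^{j-1}\times\OO(X)^{p-j}$.
\end{proof}

\begin{proposition}\label{standard}
There is a modification $g=(g',\varphi)$ of $f$ such that $g':X\to\C^{p-1}$ is finite and every $\xi_c$ is a regular zero of $g'$.
\end{proposition}

\begin{proof}
We first pass from $f$ to $G$. Take a generic basis $w_1,\dots,w_p$ of $\C^p$, with dual basis $\lambda_1,\dots,\lambda_p$, and write $G=f+\sum\chi_iw_i$ with $\chi_i\in\m^N$. We regard the $\lambda_i$ and $\chi_i$ as independent generic parameters.

We claim that $w_j$ is admissible for $f+\sum_{i<j}\chi_iw_i$. The projection in question has components $\lambda_if+\chi_i$ for $i<j$, and $\lambda_if$ for $i>j$. By (W2), $f$ is an immersion at the points of $\Gamma\setminus|z|$. It also separates any two points of $\Gamma$ which do not lie in the same member of $z$. As the $\lambda_i$ vary, the projection loses the first property at a given point in codimension $\ell>1$, and the second at a given pair in codimension $p-1>2$. So it has both properties. For generic $\lambda_i$ it is also finite on $\Gamma$ and cuts out the members of $z$, and (A1) holds. This proves the claim.

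Applying Lemma \ref{move} $p$ times, we get a modification congruent to $G$ modulo $J^N$. Applying it $p-1$ more times, with Lemma \ref{model}(ii), we get a modification $(g',\varphi)$ with $g'\equiv F\bmod J^N$. Since $J^N\subset J_\Xi^2$, Lemma \ref{model}(i) holds for $g'$. Finally, by Lemma \ref{shear} we can make $g'$ finite and $\Gamma$ the full preimage of $g'(\Gamma)$. Then each $\xi_c$ is an entire fiber of $g'$.
\end{proof}

\section{The cancellation}\label{cancel}

\begin{proof}[Proof of Theorem \ref{cancellation}]
Take $g=(g',\varphi)$ from Proposition \ref{standard}, and let $B\subset\C^{p-1}$ be the closed image of $Z(g')$. We identify $C$ with the closed curve $g'(\Gamma)\subset B$. By Observation \ref{embed} it has a smooth open neighborhood $U\subset B$, of dimension $\mu$, over which $Z(g')\to B$ is an isomorphism. So $\E$ is a bundle on $U$, and $\varphi$ defines a section of it.

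By (W2) this section vanishes on $C$ exactly at $z$, and it is transversal there. Hence $v_0=\varphi/\psi$ is a nowhere vanishing section of $\E|_C$.

Let $\NN$ be the normal bundle of $C$ in $U$. Extend $v_0$ to a section $v$ of $\E$ on the first infinitesimal neighborhood $C^{(1)}$ of $C$ in $U$. The image of $\varphi$ in $\E/\langle v\rangle$ vanishes on $C$, so it defines a map of bundles of rank $\mu-1$,
$$\nu:\NN\longrightarrow\E|_C/\langle v_0\rangle .$$
Changing $v$ by a homomorphism $\varepsilon:\NN\to\E|_C$ changes $\nu$ by $-\psi\varepsilon$. Thus $\nu$ can be replaced by any homomorphism with the same restriction to $z$.

We claim that $\nu$ can be made an isomorphism. At a point of $z$ the derivative of $\varphi$ is block triangular, with diagonal blocks $d\psi\otimes v_0$ and $\nu$. So $\nu$ is invertible at $z$. The derivative of the section $g'$ identifies the normal bundle of $U$ in $H$ with $\E^{p-1}$. This gives
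$$\det\NN^{*}\otimes\det\bigl(\E|_C/\langle v_0\rangle\bigr)\cong K_C^{-1}\otimes L|_C .$$
Since $g\equiv f\bmod\m^N$, this isomorphism takes $\det\nu$ to $o_\xi/d\psi$ at $\xi\in z$, up to a sign independent of $\xi$. By (W3), $\det\nu|_z$ therefore extends to an isomorphism of the determinant bundles over $C$.

On a smooth affine curve every vector bundle of positive rank is the sum of its determinant and a trivial bundle. So the isomorphism of determinants comes from an isomorphism $\NN\to\E|_C/\langle v_0\rangle$. At $z$ it differs from $\nu$ by automorphisms of determinant one. These are products of elementary automorphisms, and hence they extend over $C$. This proves the claim. We fix $v$ such that $\nu$ is an isomorphism.

The universal family over $C^{(1)}$ is a closed subscheme of $g'^{-1}(C^{(1)})\subset X$. So $v$ is induced by a function on $X$, which we also call $v$. Because $\nu$ is an isomorphism, the locus in $U$ where the sections $\varphi$ and $v$ are linearly dependent is a disjoint union $C\sqcup C'$ of closed subsets of $U$. The set
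$$B'=C'\cup(B\setminus U)$$
is closed in $\C^{p-1}$ and disjoint from $C$. Choose a polynomial $b$ on $\C^{p-1}$ which equals $1-\psi$ on $C$ and lies in $I_{B'}^N$. Put
$$\tilde f=\bigl(g',\ \varphi+(b\circ g')\,v\bigr).$$

This map is finite because $g'$ is. Let $\xi\in Z(g')$ lie over $y\in B$. The class of the last coordinate of $\tilde f$ in $\OO_\xi/\C$ is $\varphi+b(y)v$. There are three cases.
\begin{itemize}
\item If $y\in C$, this class is $v_0\ne0$.
\item If $y\in B'$, it is the class of $\varphi$, so nothing has changed.
\item Otherwise $\varphi$ and $v$ are linearly independent at $\xi$, and the class is nonzero.
\end{itemize}
Therefore $Z(\tilde f)=Z(f)\setminus z$. The remaining zeros lie over $B'$, where $b\circ g'$ vanishes to order $N$. So their jets are preserved.
\end{proof}

\section{Examples and applications}\label{examples}

We write $c_i=c_i(-TX)\in\CH^i(X)$. By Theorem \ref{main}, each formula for a Thom polynomial in the range (\ref{range}) becomes an existence criterion.

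\subsection{The Giambelli--Thom--Porteous formula}
Let $Q=\C[x_1,\dots,x_s]/(x_1,\dots,x_s)^2$ with $s\ge2$. Then $\mu=s$, $a=s^2$ and $\delta=\binom s2$. Let $\ell\ge\binom s2+3$ and $\dim X=s(s+\ell)$. Then $X$ has a finite map to $\C^{\dim X+\ell}$ whose differential has kernel of dimension less than $s$ everywhere if and only if
$$\det(c_{\ell+s+j-i})_{1\le i,j\le s}=0 .$$

\subsection{Morin singularities}
For $A_k$ we have $Q=\C[x]/(x^{k+1})$, $\delta=0$ and $n=k(\ell+1)$. So Theorems \ref{main} and \ref{prescribed} hold for all $k\ge2$ and $\ell\ge3$. For $k=2$, being $Q$-free means that all local algebras have dimension at most two. By Ronga's formula \cite{Ro}, a smooth affine variety of dimension $2\ell+2$ has such a finite map to $\C^{3\ell+2}$ if and only if
$$c_{\ell+1}^2+\sum_{i=1}^{\ell+1}2^{i-1}c_{\ell+1-i}\,c_{\ell+1+i}=0 .$$

\subsection{Multiple points}
Let $Q=\C^r$ with $r\ge3$, and let $\ell\ge3$. Theorem \ref{main} says that a smooth affine variety of dimension $(r-1)\ell$ has a finite map to $\C^{r\ell}$, with no fiber containing $r$ distinct points or a flat limit of such points, if and only if its $r$-fold point class vanishes. For $r\le7$ every scheme of length $r$ is such a limit \cite{CEVV}, so the condition on the map is that all fibers have length less than $r$.

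For $r=3$ we can use the triple point formula \cite{Kl}. Its terms containing $f^*f_*$ vanish, since the target is an affine space. So a smooth affine $2\ell$-fold has a finite map to $\C^{3\ell}$ with all fibers of length at most two if and only if
$$2c_\ell^2+\sum_{i=1}^{\ell}2^{i}c_{\ell-i}\,c_{\ell+i}=0 .$$

\subsection{The role of the Chow group}
Let $Q$ be local. If $\CH_0(X)=0$, for example if $X$ is unirational, then by Theorem \ref{prescribed} every finite subset of $X$ is the $Q$-locus of a finite map.

On the other hand the obstruction is nonzero for suitable $X$, although its cohomology class lies in $H^{2n}(X;\mathbb Z)=0$. We adapt the examples of \cite{BMS}. Let $\bar C$ be a smooth projective curve of genus $\gamma\ge2$, with canonical divisor $K$. Let $X=\prod_{i=1}^n(\bar C\setminus\{q_i\})$, with $(q_1,\dots,q_n)$ very general. If $k_i$ is the canonical class of the $i$th factor, then $c(-TX)=\prod(1+k_i)$ and $k_i^2=0$. So each Schur polynomial of degree $n$ evaluates to a positive multiple of $k_1\cdots k_n$. The same holds for $\Tp(Q)$, which is a nonzero combination of Schur polynomials with nonnegative coefficients \cite{PW}.

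Suppose that $k_1\cdots k_n$ were torsion. The product of the correspondences $x\mapsto x-q_i$ kills the zero-cycles on $\bar C^n\setminus X$. Hence the exterior product of the cycles $K-(2\gamma-2)q_i$ would be torsion in $\CH_0(\bar C^n)$ for very general, and then for all, $(q_1,\dots,q_n)$. But this family of cycles acts on holomorphic $n$-forms as multiplication by $(2-2\gamma)^n$. This contradicts Mumford's theorem \cite[Ch.~10]{Vo}. So $\tau_Q(X)\ne0$.

\begin{remark}
We do not know whether the bound $\ell\ge\delta+3$ can be lowered. For $\dim X>\mu\ell+a$ the other classes of the avoiding ideal of \cite{FR} can also obstruct, and we make no claim about that range.
\end{remark}

\end{document}
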